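\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb R}
\def\H{\mathbb H}
\def\F{\mathcal F}
\def\Lie{\mathfrak L}
\def\eps{\varepsilon}
\def\tr{\operatorname{tr}}
\def\dv{\,d\mathrm{vol}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\title{An Alexandrov theorem for asymptotically hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Neves and Tian foliated the end of an asymptotically hyperbolic $3$-manifold with positive mass aspect by surfaces of constant mean curvature, and proved uniqueness among stable spheres with pinched radii. We show that if the scalar curvature is at least $-n(n-1)$ and is regular at infinity, then every closed embedded hypersurface of constant mean curvature that encloses a large compact set is a leaf. This holds in all dimensions $n\geq3$, with no assumption on stability, topology, area or position. Without any curvature condition, we show that an end with timelike mass vector has exactly one foliation by closed hypersurfaces of constant mean curvature.
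\end{abstract}

\maketitle

\section{Introduction}

Huisken and Yau \cite{HY} defined the center of mass of an asymptotically Schwarzschild $3$-manifold by means of a foliation by spheres of constant mean curvature (CMC). For negative cosmological constant, such foliations were constructed by Rigger \cite{Rigger} and by Neves and Tian \cite{NT1,NT2}. The paper \cite{NT2} covers all asymptotically hyperbolic $3$-manifolds with positive mass aspect function. Its uniqueness statement applies to surfaces that are spheres, are stable, and have outer and inner radii differing by a bounded amount.

These restrictions have since been relaxed. Nerz \cite{Nerz} allowed any timelike mass vector and slower decay, and proved uniqueness among spheres with controlled instability and comparable radii. For metrics asymptotic to Anti-de Sitter-Schwarzschild, Chodosh, Eichmair, Shi and Zhu \cite{CESZ} replaced the condition on the radii of a stable sphere by a bound on its Hawking mass. See also \cite{CCS} for the center of mass and \cite{MP} for other conformal infinities. In the exact Anti-de Sitter-Schwarzschild metric much more is true: by Brendle's extension \cite{Brendle} of Alexandrov's theorem, every closed embedded CMC hypersurface is a centered sphere. His proof relies on the warped product structure.

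We prove an Alexandrov theorem for large hypersurfaces in ends with no symmetry. In the setting of \cite{NT2} it reads as follows. \emph{If the mass aspect function is positive, the metric is smoothly conformally compact, and the scalar curvature is at least $-6$, then every closed connected embedded CMC surface that encloses a sufficiently large compact set is a leaf of the Neves--Tian foliation.} Thus the three restrictions become conclusions. The full result, Theorem \ref{main}, holds in every dimension. It also shows, with no curvature condition, that the foliation is unique among all CMC foliations.

Once stability is dropped, large spheres can be joined by tiny necks, as in the constructions of Butscher and Mazzeo \cite{BM} and Ma \cite{Ma}. This really happens in some asymptotically hyperbolic ends (Example \ref{example}), so perturbation theory alone cannot give the theorem. We first use the Heintze--Karcher inequality \cite{MR,Brendle} to show that the outer part of the hypersurface is close to a union of horospheres. Here we follow the ideas of \cite{CM,DM,MS}, but we have no area bound and the radii tend to infinity. We then cut off an outermost bubble and apply a balancing formula \cite{KKMS}. The necks can only pull this bubble toward the center. To first order the ambient metric acts on it through the scalar curvature, as in the work of Brendle and Eichmair \cite{BE}, and this force also points inward, up to a negligible error. The decisive point is that the second order force is strictly inward whenever the mass aspect tensor is nonzero. We obtain this sign from a second variation argument modeled on \cite{ACG}. Hence there are no bubbles, and an identity of Kazdan--Warner type \cite{KW} centers the hypersurface, as it does in \cite{NT2}.

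We point out the limits of the result. We keep the asymptotics of \cite{NT2}, which are stronger than those of \cite{Nerz}. Hypersurfaces that do not enclose the center are treated only when their mean curvature is close to $n-1$. Null or zero mass vectors are not treated.

Section \ref{sdef} states the results and Section \ref{sprel} collects formulas. Sections \ref{sint} and \ref{shoro} describe the outer part of a CMC hypersurface, and Section \ref{ssph} shows that star-shaped hypersurfaces are nearly round. The second order force is computed in Section \ref{sforce} and used in Section \ref{sbub} to exclude bubbles. Section \ref{sfol} completes the proofs.

\section{Definitions and statement of main theorem}\label{sdef}

\subsection{Definitions}
Throughout, $n\geq3$ and $m=n-1$. The round metric of $S^m$ is $g_0$ and its measure is $d\theta$. We view $\H^n$ as the hyperboloid of points $Z=(\cosh r,\sinh r\,\theta)$ in $\R^{1,n}$, with metric $b=dr^2+\sinh^2r\,g_0$ and connection $D$. We put $V=\cosh r$.

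\begin{defi}\label{ah}
A smooth Riemannian $n$-manifold $(M,g)$ is \emph{asymptotically hyperbolic} if the complement of a compact set is identified with $\{r>r_1\}\subset\H^n$ in such a way that
$$g=b+\frac{h}{n\sinh^{n-2}r}+Q,\qquad \sum_{k\leq3}|D^kQ|\leq C_1e^{-(n+1)r},$$
where $h$ is a smooth symmetric $2$-tensor on $S^m$. Its \emph{mass vector} is
$$\mathbf p=\int_{S^m}(1,\theta)\tr_{g_0}h\,d\theta\in\R^{1,n}.$$
\end{defi}

For $n=3$ this is the class of \cite{NT2}. An isometry of $\H^n$ preserves the form of $g$ and acts on $\mathbf p$ by the corresponding Lorentz transformation \cite{Wang}. So if $\mathbf p$ is timelike, as it is when $\tr_{g_0}h>0$, we can choose \emph{balanced} coordinates, in which $\mathbf p=(p_0,0)$ with $p_0\neq0$.

Let $R_g$ be the scalar curvature and $E=R_g+nm$. We say that $g$ satisfies hypothesis (E) if
\begin{itemize}
\item[(E1)] the tensor $h$ vanishes at no point of $S^m$;
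\item[(E2)] $E\geq0$ outside a compact set, and $V^nE$ is of class $C^n$ up to the boundary of the Poincar\'e ball.
\end{itemize}
Both conditions are invariant under isometries of $\H^n$. Condition (E1) holds if $\tr_{g_0}h>0$. The regularity in (E2) is automatic if $E=0$ near infinity, or if $V^{-2}g$ extends smoothly to the closed ball.

A \emph{CMC hypersurface} is a closed, connected, smoothly embedded hypersurface $\Sigma\subset\{r>r_1\}$ whose outward mean curvature $H_g$ is constant. It bounds a bounded open set $\Omega\subset\H^n$, and we put $\underline r=\min_\Sigma r$. We call $\Sigma$ \emph{enclosing} if $\Omega$ contains $\{r\leq r_1\}$. An enclosing $\Sigma$ is \emph{outer-minimizing} if no bounded set containing $\Omega$ has smaller $g$-perimeter.

Quantities without the index $g$ refer to the metric $b$. Thus $\nu$, $A$, $H$, $\nabla$ and $d\mu$ are the hyperbolic outward normal, shape operator, mean curvature, connection and measure of $\Sigma$. We set
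$$c=\langle\nu,\partial_r\rangle,\qquad W=\partial_\nu V=c\sinh r,$$
and call $\Sigma$ \emph{star-shaped} if $c\geq0$.

A \emph{CMC foliation} is the family of level sets $\{F=t\}$, for large $t$, of a smooth function $F$ near infinity that has no critical points and tends to infinity, provided these level sets have constant mean curvature.

\subsection{Statement of main result}

\begin{thm}\label{main}
Let $(M,g)$ be asymptotically hyperbolic of dimension $n\geq3$ with timelike mass vector, in balanced coordinates. Then there is a CMC foliation by spheres
$$\Sigma^\ell=\{r=\ell+u_\ell(\theta)\},\qquad H_g(\Sigma^\ell)=m\coth\ell,\qquad \ell>\ell_0,$$
with $u_\ell\to0$ in $C^1$, and there is $r_0$ such that the following hold.
\begin{itemize}
\item[(i)] Assume (E). Every CMC hypersurface in $\{r\geq r_0\}$ that is enclosing, or has $H_g\leq m+1/r_0$, is one of the $\Sigma^\ell$.
\item[(ii)] With or without (E), every enclosing CMC hypersurface in $\{r\geq r_0\}$ that is star-shaped or outer-minimizing is one of the $\Sigma^\ell$.
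\item[(iii)] With or without (E), every CMC foliation agrees with $(\Sigma^\ell)$ outside a compact set.
\end{itemize}
\end{thm}

For $n=3$ and $\tr_{g_0}h>0$, part (iii) shows that the $\Sigma^\ell$ are the stable spheres of \cite{NT2}. We also obtain a converse.

\begin{thm}\label{spacelike}
If the mass vector is spacelike, there is no CMC foliation. If moreover (E) holds, then for large $r_0$ no CMC hypersurface in $\{r\geq r_0\}$ is enclosing or has $H_g\leq m+1/r_0$.
\end{thm}

The proofs are by contradiction. A \emph{divergent sequence} is a sequence of CMC hypersurfaces $\Sigma_j$ with
$$\underline r_j\to\infty,\qquad H_g(\Sigma_j)=m\lambda_j,\qquad\lambda_j\to1.$$
We often omit the index $j$. Statements about the sequence are meant for large $j$, we pass to subsequences freely, and $C$ denotes constants independent of $j$. The main role is played by the radius
$$r_*=\max\{r(p)\,:\,p\in\Sigma,\ c(p)\leq1/2\},$$
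with $r_*=0$ if $c>1/2$ everywhere.

\section{Preliminaries}\label{sprel}

Put $e=g-b$, so that $|D^ke|\leq CV^{-n}$ for $k\leq3$. On any hypersurface,
\begin{equation}\label{struct}
\text{$H_g-H$ is a smooth function of $(e,De,\nu,A)$, affine in $A$,}
\end{equation}
which vanishes when $e$ and $De$ do.

\begin{lemm}\label{mean}
The following hold for large $r$.
\begin{itemize}
\item[(i)] $|H_g-H|\leq CV^{-n}(1+|A|)$. Where $|A|+|\nabla A|$ is bounded, we have $|\nabla(H_g-H)|\leq CV^{-n}$ and
$$V^n(H_g-H)=-\tfrac12\tr_{g_0}h+O\big(|\nu-\partial_r|+|A-I|+V^{-1}\big).$$
\item[(ii)] A CMC hypersurface has $H_g>m$. If it is enclosing, then $H_g\leq m+Ce^{-2\underline r}$.
\end{itemize}
\end{lemm}

\begin{proof}
Differentiating the area element shows that coordinate spheres have
$$H_g=m\coth r-\tfrac12\sinh^{-n}r\,\tr_{g_0}h+O(e^{-(n+1)r}).$$
With \eqref{struct} this gives (i). For (ii), compare with the coordinate spheres through the farthest and the nearest point of $\Sigma$.
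\end{proof}

Fix $\lambda\geq1$. For a hypersurface $S$ bounding a region $\Omega$, a metric $g$ near $\overline\Omega$, and a symmetric $2$-tensor $k$, set
$$\F_g(k;S)=\frac12\int_S\tr^g_Sk\,d\mu_g-\frac{m\lambda}2\int_\Omega\tr^gk\dv_g.$$
This is the derivative of area minus $m\lambda$ times volume when the metric varies in the direction $k$. If $X$ is a Killing field of $b$, moving $S$ by its flow has the same effect as pulling back $g$. This gives the balancing formula
\begin{equation}\label{flux}
\int_S(H_g-m\lambda)\,g(X,\nu_g)\,d\mu_g=\F_g(\Lie_Xe;S).
\end{equation}
For $g=b$, letting $X$ run over all Killing fields and viewing $\nu$ in $\R^{1,n}$,
\begin{equation}\label{flux0}
\int_S(H-m\lambda)\,Z\wedge\nu\,d\mu=0.
\end{equation}

If $\xi\in\R^{1,n}$ is future pointing and $\langle\xi,\xi\rangle=1-\lambda^2$, put
$$\phi_\xi=\lambda+\langle Z,\xi\rangle,\qquad B_\xi=\{\phi_\xi>0\}.$$
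Then $B_\xi$ is a geodesic ball, or a horoball if $\lambda=1$. Its boundary has $A=\lambda I$ and $\nu=\lambda Z-\xi=-D\phi_\xi$. Let
$$R'(k)=\operatorname{div}\operatorname{div}k-\Delta\tr k+m\tr k$$
be the linearization of the scalar curvature at $b$. The next identity goes back to Miao and Tam \cite{MT}.

\begin{lemm}\label{ball}
If $\lambda>1$, then $\F_b(k;\partial B_\xi)=-\frac12\int_{B_\xi}\phi_\xi R'(k)\dv$.
\end{lemm}

\begin{proof}
We have $D^2\phi_\xi=(\phi_\xi-\lambda)b$. Two integrations by parts give
$$\int_{B_\xi}\phi_\xi R'(k)\dv=m\lambda\int_{B_\xi}\tr k\dv+\int_{\partial B_\xi}\big(k(\nu,\nu)-\tr k\big)d\mu.\qedhere$$
\end{proof}

We also use the half-space model $b=x^{-2}(|dy|^2+dx^2)$, where $y\in\R^m$ and $x>0$. The \emph{standard horoball} is $B=\{|y|^2+x^2<x\}$, and its \emph{base point} is $(0,0)$. In the coordinates
$$z=\frac{y}{|y|^2+x^2},\qquad e^\sigma=\frac{|y|^2+x^2}{x},$$
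we have
$$b=d\sigma^2+e^{2\sigma}|dz|^2,\qquad B=\{\sigma<0\},\qquad x=\frac{e^\sigma}{1+e^{2\sigma}|z|^2}.$$
The horospheres $\{\sigma=t\}$ have $A=I$. On the graph $\sigma=t+u(z)$ the linear part of $A-I$ is $-e^{-2t}\nabla^2u$, where $\nabla^2$ is the flat Hessian.

\section{Integral estimates}\label{sint}

For $p\in\Sigma$, let $\rho(p)$ be the radius of the largest open geodesic ball in $\Omega$ that has $p$ on its boundary. The principal curvatures satisfy $\kappa_i\leq\coth\rho$. We start with the identity behind the Heintze--Karcher inequality.

\begin{lemm}\label{HK}
$\displaystyle\int_\Omega V\dv=\int_\Sigma V\int_0^{\tanh\rho}\prod_i(1-s\kappa_i)\,ds\,d\mu$.
\end{lemm}

\begin{proof}
The function $V$ is the average of the two functions $\cosh r\pm\theta_1\sinh r$, and each of these equals $1/x$ in suitable half-space coordinates. So we may replace $V$ by $1/x$.

Let $N^x$ be the vertical component of the Euclidean normal, and let $k_i$ be the Euclidean principal curvatures. Then $\kappa_i=xk_i-N^x$. The Euclidean ball of radius $t$ tangent to $\Sigma$ from inside at a point of height $x$ has hyperbolic principal curvatures $1/s$, where $s=t/(x-tN^x)$. Up to a null set, $\Omega$ is the disjoint union of the Euclidean normal segments that end at the centers of the largest inscribed balls. Along each segment $s$ runs from $0$ to $\tanh\rho$, and
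$$(x-tN^x)^{-n-1}\prod_i(1-tk_i)\,dt=x^{-n}\prod_i(1-s\kappa_i)\,ds.$$
Integrate this against the Euclidean area element $x^md\mu$.
\end{proof}

\begin{prop}\label{deficit}
Along a divergent sequence,
$$\int_\Sigma V(1-\lambda\tanh\rho)_+^n\,d\mu\leq C(1+r_*).$$
\end{prop}

\begin{proof}
The vector field $DV$ satisfies $\Lie_{DV}g=2Vb+O(V^{-m})$. The first variation formula in the metric $g$ and the divergence theorem in the metric $b$ give
\begin{equation}\label{mink}
\int_\Sigma V\,d\mu=n\lambda\int_\Omega V\dv+O\Big(\int_\Sigma V^{-m}d\mu\Big).
\end{equation}
Lemma \ref{mean}(i) and $\kappa_i\leq\coth\rho$ imply $|A|\leq C\coth\rho$. Hence $s|H-m\lambda|\leq CV^{-n}$ for $0\leq s\leq\tanh\rho$. The factors $1-s\kappa_i$ are nonnegative in this range, so the arithmetic-geometric mean inequality yields
$$n\lambda\int_0^{\tanh\rho}\prod_i(1-s\kappa_i)\,ds\leq1-(1-\lambda\tanh\rho)_+^n+CV^{-n}.$$
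By Lemma \ref{HK} and \eqref{mink},
\begin{equation}\label{def1}
\int_\Sigma V(1-\lambda\tanh\rho)_+^n\,d\mu\leq C\int_\Sigma V^{-m}d\mu.
\end{equation}

We split the right side into three parts. The integral over $\{\rho\leq1\}$ is absorbed by the left side, because $\underline r\to\infty$.

On $\{r>r_*\}$ we have $c>1/2$. A radial ray can only leave $\Omega$ there, so it meets this part of $\Sigma$ at most once. The radial projection has Jacobian $c/\sinh^mr$, so this part contributes at most $2|S^m|$.

On $\{\rho>1,\ r\leq r_*\}$ the inward normal segments of length $1/2$ are disjoint, and the Jacobian of the normal exponential map is bounded below along them. This part therefore contributes at most
$$C\int_{\{r\leq r_*+1\}}V^{-m}\dv\leq C(1+r_*).\qedhere$$
\end{proof}

\section{Approximation by horospheres}\label{shoro}

Let $\Sigma_j$ be a divergent sequence, and let $p_j\in\Sigma_j$ satisfy $r(p_j)\geq r_*$. Choose half-space coordinates in which $p_j$ is the point $p=(0,1)$ and the origin of $\H^n$ is $(0,e^{r(p_j)})$. On compact sets,
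$$g\to b\ \text{ in }C^3,\qquad r-r(p_j)\to-\log x,\qquad\partial_r\to-x\partial_x.$$

\begin{prop}\label{horo}
There is a locally finite family $\mathcal B$ of pairwise disjoint open horoballs such that, along a subsequence:
\begin{itemize}
\item[(i)] $\Sigma_j$ converges locally in Hausdorff distance to $\Sigma_\infty=\bigcup_{B\in\mathcal B}\partial B$;
\item[(ii)] each compact subset of a member of $\mathcal B$ lies in $\Omega_j$ for large $j$;
\item[(iii)] away from the points where two members of $\mathcal B$ are tangent, the convergence is in $C^3$ with multiplicity one.
\end{itemize}
\end{prop}

\begin{proof}
We have $(1+r_*)e^{-r(p_j)}\to0$. By Proposition \ref{deficit} there are numbers $T_j\to\infty$ such that, with $G_j=\{\rho\geq T_j\}\subset\Sigma_j$, the area of $\Sigma_j\setminus G_j$ in each compact set tends to zero.

Pass to a subsequence so that $\Sigma_j$ converges locally to a closed set $\Sigma_\infty$. We may also assume that each component of its complement is either \emph{inner}, meaning that its compact subsets eventually lie in $\Omega_j$, or has the same property for the complement of $\Omega_j$. Let $\mathcal B$ consist of the inner components that are horoballs. This family is locally finite by volume comparison.

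Suppose that $q_j\in G_j$ converge to $q$ along a subsequence, together with their normals. The inscribed balls at $q_j$ converge to an open horoball $B$ that is contained in an inner component and has $q\in\partial B$. We claim that $\partial B\subset\Sigma_\infty$, so that $B\in\mathcal B$.

Suppose not. Choose coordinates $(z,\sigma)$ for $B$ in which $\{|z|\leq a,\ |\sigma|\leq a\}$ misses $\Sigma_\infty$ for some $a>0$. Fix $T>|z(q)|$, and choose the constant in $\psi=|z|^{-m}-\mathrm{const}$ so that $\psi(z(q))>0$ and $\psi<0$ on $|z|=T$. Note that $\Delta\psi>0$. Over the annulus $a\leq|z|\leq T$ consider the graphs
$$\sigma=\tau(\psi-t),\qquad0\leq t\leq2\max\psi.$$
For small $\tau>0$ they have $H<m$ and their boundaries avoid $\Sigma_\infty$. The last of them lies in $B$, and together they cover a neighborhood of $q$. So for large $j$ one of them touches $\Sigma_j$ from inside $\Omega_j$ at an interior point. This contradicts $H_g(\Sigma_j)>m$ and proves the claim.

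Since $H_g$ is bounded, the monotonicity formula bounds the area of $\Sigma_j$ from below near each point of $\Sigma_\infty$. So each such point is a limit of points of $G_j$. This proves (i) and (ii).

Now let $q$ lie on exactly one horosphere $\partial B$, and let $U$ be a small ball around $q$. The inward normal segments of length $\tau$ from $G_j\cap U$ are disjoint and fill a volume of at least $(1-C\tau)\tau|G_j\cap U|$. By the claim, they accumulate only on the inner collar of width $\tau$ over $\partial B\cap\overline U$, whose volume is at most $\tau|\partial B\cap U|$. Letting $j\to\infty$ and then $\tau\to0$, we obtain
$$\limsup_j|\Sigma_j\cap U|\leq|\partial B\cap U|.$$
So the area ratios of $\Sigma_j$ at a fixed small scale are close to one. Allard's theorem \cite{Allard} and Schauder estimates give (iii).
\end{proof}

\begin{cor}\label{outer}
No two members of $\mathcal B$ are tangent at a point with $x\leq1$. Moreover:
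\begin{itemize}
\item[(i)] $|A-I|+|\nabla A|\to0$ uniformly on $\Sigma_j\cap\{r\geq r_*\}$;
\item[(ii)] if $r_*=0$ for all $j$, then $c\to1$ uniformly on $\Sigma_j$.
\end{itemize}
\end{cor}

\begin{proof}
Each $B\in\mathcal B$ is either a half-space $\{x>\mathrm{const}\}$, on whose boundary the limit of $c$ is $1$, or a Euclidean ball. In the second case the limit of $c$ is at least $1/2$ on $\partial B\cap\{x<1\}$, by the definition of $r_*$, and hence on $\partial B\cap\{x\leq1\}$. Tangent horoballs have opposite normals, so the first assertion follows. In particular the convergence is $C^3$ near $p$. This gives (i), since the $p_j$ were arbitrary. If $r_*=0$, Euclidean balls cannot occur at all, which gives (ii).
\end{proof}

Suppose now that $r_*>0$ for all $j$. Take $p_j$ with $r(p_j)=r_*$ and $c(p_j)\leq1/2$. The horoball $B\in\mathcal B$ with $p\in\partial B$ is then a Euclidean ball, which we call the \emph{bubble}. After a fixed Euclidean similarity it is the standard horoball, and $p$ has some height $x_*$. Fix $T$ with $1+T^2>1/x_*$. There are no tangency points on $\partial B\cap\{|z|\geq T\}$. So near each compact part of this set, $\Sigma_j$ is a graph $\sigma=u_j(z)$ with $u_j\to0$ in $C^3$.

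\begin{lemm}\label{cap}
The graph of $u_j$ over $\{|z|=T\}$ bounds a closed disc $\mathcal D_j\subset\Sigma_j\cap\{r>r_*\}$. These discs converge to the closure of $\partial B\cap\{|z|\geq T\}$ in Euclidean Hausdorff distance, and in $C^3$ away from the base point.
\end{lemm}

\begin{proof}
For small $a$, the disc $K=\{|y|\leq a,\ x=x_*/2\}$ lies in $B$, hence in $\Omega_j\cap\{r>r_*\}$. A radial ray through $K$ crosses $\Sigma_j$ exactly once beyond $K$, and does so transversally. So the crossing points form a smooth closed disc. The rays converge to vertical lines, and they stay in $\Omega_j$ on compact subsets of $B$. Hence this disc converges to the lower part of $\partial B$ over $\{|y|\leq a\}$, and away from the base point it is the graph of $u_j$. Its union with the graph of $u_j$ over an annular region is $\mathcal D_j$.
\end{proof}

\begin{prop}\label{easy}
If the $\Sigma_j$ are enclosing, and are star-shaped or outer-minimizing, then $r_*=0$ for large $j$.
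\end{prop}

\begin{proof}
Otherwise there is a bubble $B$. The limit of $c$ is negative on the upper half of $\partial B$, so the $\Sigma_j$ are not star-shaped.

If $B$ is tangent to no other member of $\mathcal B$, then Lemma \ref{cap} shows that $\Sigma_j$ has a closed component near $\partial B$. This is impossible, since $\Sigma_j$ is connected and enclosing.

So there is a tangency point $q$. Let $U_a$ be the ball of radius $a$ around $q$. For small $a$ and large $j$, the set $U_a\setminus\Omega_j$ has volume at most $Ca^{n+1}$. By the coarea formula, $|\partial U_{a'}\setminus\Omega_j|\leq Ca^n$ for some $a'\in(a/2,a)$. On the other hand $|\Sigma_j\cap U_{a/2}|\geq C^{-1}a^{n-1}$. Hence $\Omega_j\cup U_{a'}$ has smaller perimeter than $\Omega_j$ when $a$ is small.
\end{proof}

\section{Approximation by geodesic spheres}\label{ssph}

This section takes place in $\H^n$. Let $S$ be a closed connected hypersurface with $c\geq1/4$ and $L=\min_SV\geq2$. Then $S$ is a radial graph over $S^m$, we have $V/5\leq W\leq V$, and $d\mu$ is comparable to $V^md\theta$. Fix $\lambda\in(1,2]$ and define
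$$f=H-m\lambda,\qquad\xi=\lambda Z-\nu,\qquad U=\lambda V-W.$$
At each point, $\partial B_\xi$ is the sphere tangent to $S$ with mean curvature $m\lambda$. The vector $\xi$ is timelike with time component $U>0$, so its Euclidean norm satisfies $|\xi|\leq\sqrt2\,U$. Put $m^*=m/(m-1)$.

\begin{prop}\label{round}
Suppose that $|f|+|\nabla f|\leq\Lambda V^{-n}$ and $|f|\leq\delta V^{-n}$. Then, with $C=C(n,\Lambda)$:
\begin{itemize}
\item[(i)] $|\xi|\leq C/L$ and $1+|\nabla V|^2\leq CV/L$;
\item[(ii)] for some value $\xi_0$ of $\xi$,
$$\int_SV|A-\lambda I|^2d\mu\leq C\delta^2L^{-n},\qquad\|\xi-\xi_0\|_{L^{m^*}(S^m)}\leq C\delta L^{-m}.$$
\end{itemize}
\end{prop}

\begin{proof}
We have $\nabla^2V=VI-WA$, $\nabla W=A\nabla V$ and $1+|\nabla V|^2=V^2-W^2$. With the Codazzi equation these give
\begin{align}
\Delta U&=W|A-\lambda I|^2-f(V-\lambda W)-\langle\nabla f,\nabla V\rangle,\label{lapU}\\
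\Delta V^{1-m}&=(m-1)V^{-n}\,(mWU-m+fVW).\notag
\end{align}
Also $1+|\nabla V|^2\leq2VU$ and $|V-\lambda W|\leq U\leq\sqrt{2VU}$. Therefore
$$\Delta(U+V^{1-m})\geq V^{-n}\big(C^{-1}VU-C\sqrt{VU}-C\big).$$
At a maximum point of $U+V^{1-m}$ we get $VU\leq C$. So $U\leq C/L$ everywhere, which proves (i).

For (ii), put $\mathcal E^2=\int_SV|A-\lambda I|^2d\mu$. A unit tangent vector $v$ has squared Euclidean length $1+2(\nabla_vV)^2\leq CV/L$ in $\R^{1,n}$, and $d\xi(v)=(\lambda I-A)v$. By the Sobolev--Poincar\'e inequality on $S^m$ and the Cauchy--Schwarz inequality, some value $\xi_0$ satisfies
\begin{equation}\label{poinc}
\|\xi-\xi_0\|_{L^{m^*}}\leq C\int_SV^{1-m}|A-\lambda I|\,(V/L)^{1/2}d\mu\leq C\mathcal EL^{(1-m)/2}.
\end{equation}
Integrating \eqref{lapU} and using $\Delta V=m(V-\lambda W)-fW$ gives an identity of Obata type \cite{Obata}:
$$\int_SW|A-\lambda I|^2d\mu=\int_SWf^2d\mu-(m-1)\int_Sf(V-\lambda W)\,d\mu.$$
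The vector $Y=WZ-V\nu$ has zero time component, and $|Y|^2=V^2-W^2\leq CV/L$. It satisfies $\langle Y,\xi\rangle=V-\lambda W$, and $\int_SfY\,d\mu=0$ by \eqref{flux0}. Hence
$$\Big|\int_Sf(V-\lambda W)\,d\mu\Big|=\Big|\int_Sf\langle Y,\xi-\xi_0\rangle\,d\mu\Big|\leq\frac{C\delta}{L}\int_{S^m}|\xi-\xi_0|\,d\theta.$$
With \eqref{poinc} we obtain $\mathcal E^2\leq C\delta^2L^{-n}+C\delta L^{-n/2}\mathcal E$, and (ii) follows.
\end{proof}

\section{The force on a horoball}\label{sforce}

In this section $\lambda=1$ and $B$ is the standard horoball. Let $\mathsf h\neq0$ be a constant symmetric $m\times m$ matrix, and consider the model metrics
$$g_\eps=b+\eps e_1,\qquad e_1=x^{n-2}\,\mathsf h_{\alpha\beta}\,dy^\alpha dy^\beta.$$
The dilation field $X=y\cdot\partial_y+x\partial_x=\partial_\sigma-z\cdot\partial_z$ moves $\partial B$ outward with unit normal speed, and $\Lie_Xe_1=ne_1$.

The level sets of $x$ are flat, with shape operator $I-\frac n2\eps x^n\mathsf h+O(\eps^2)$. It follows that $\mathrm{Ric}(g_\eps)+mg_\eps=\eps x^n\mathsf T+O(\eps^2)$, where in the frame $(x\partial_y,x\partial_x)$
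\begin{equation}\label{ric}
\mathsf T=\frac n2\begin{pmatrix}(\tr\mathsf h)I-\mathsf h&0\\0&-(n-2)\tr\mathsf h\end{pmatrix}\neq0.
\end{equation}
This matrix has trace zero. So $R'(e_1)=0$, and for some constant $\beta$
\begin{equation}\label{scal}
R_{g_\eps}=-nm+\eps^2\beta x^{2n}+O(\eps^3x^{3n}).
\end{equation}

Write the $g_\eps$-mean curvature of $\partial B$ as $m+\eps H_1(z)+O(\eps^2)$. The function $H_1$ is even. In the coordinates $(z,\sigma)$ the components of $e_1$ are rational in $z$, and $\nabla^kH_1=O(|z|^{-2n-k})$. Exchanging the variation of the metric with that of the hypersurface, we find
\begin{equation}\label{mixed}
\frac d{dt}\Big|_{t=0}\F_b(e_1;\{\sigma=tu\})=\int_{\R^m}H_1u\,dz
\end{equation}
for $u$ with compact support, and then for $u$ bounded in $C^1$.

By Lemma \ref{ball} and approximation by balls, $\F_b(e_1;\cdot)$ vanishes on all the horospheres $\{\sigma=t\}$. Hence $\int H_1\,dz=0$. The first moments of $H_1$ vanish by symmetry. So the Newtonian potential $u_1$ of $H_1$ satisfies
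$$\Delta u_1=H_1,\qquad\nabla^ku_1=O(|z|^{-m-k}).$$
We define
$$\Gamma_0=\frac d{d\eps}\Big|_{\eps=0}\F_{g_\eps}(ne_1;\partial B),\qquad
\Gamma=\Gamma_0+n\int_{\R^m}H_1u_1\,dz+\frac\beta2\int_Be^\sigma x^{2n}\dv.$$

\begin{prop}\label{force}
$\Gamma<0$.
\end{prop}

\begin{proof}
The graph $G_\eps=\{\sigma=\eps u_1\}$ has $g_\eps$-mean curvature
$$\mathcal H(\eps,z)=m+\eps^2H_2(z)+O(\eps^3).$$
In this and the other expansions below, first order coefficients are $O(|z|^{-m})$ and higher order ones are $O(|z|^{-2m})$, as are their derivatives.

Formula \eqref{flux} holds for the noncompact hypersurface $G_\eps$. Indeed, consider the area element at $z$ minus $m$ times the volume of the column $\{\sigma<\eps u_1(z)\}$. This is an integrable function of $z$, since the terms $e^{m\eps u_1}$ cancel. Dilating the graph has the same effect on its integral as pulling back the metric, and the boundary term of the first variation on $\{|z|=a\}$ is $O(a^{-2})$.

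The coefficient of $\eps^2$ in \eqref{flux}, together with \eqref{mixed}, gives $\int H_2\,dz=\Gamma_0+n\int H_1u_1\,dz$. By scaling, $\int_Be^\sigma x^{2n}\dv=(2n+1)^{-1}\int_{\partial B}x^{2n}dz$. Thus
\begin{equation}\label{Gam}
(2n+1)\Gamma=(2n+1)\int H_2\,dz+\frac\beta2\int_{\partial B}x^{2n}dz.
\end{equation}

Dilation by $e^t$ pulls $g_\eps$ back to $g_{e^{nt}\eps}$. Hence the graph $\sigma=t+e^{nt}\eps u_1(e^tz)$ has $g_\eps$-mean curvature $\mathcal H(e^{nt}\eps,e^tz)$. At $t=0$ this family has normal speed $\varphi=1+\eps\varphi_1+O(\eps^2)$ and tangential speed $O(\eps)$. Let $\gamma=|dz|^2+\eps\gamma_1+O(\eps^2)$ be the induced metric of $G_\eps$, and let $\mathring A=\eps\mathring A_1+O(\eps^2)$ be its trace free second fundamental form. With all quantities computed in $g_\eps$, the variation of the mean curvature is
\begin{equation}\label{jac}
\eps^2(2nH_2+z\cdot\nabla H_2)=-\Delta_\gamma\varphi-\big(|A|^2+\mathrm{Ric}(\nu,\nu)\big)\varphi+O(\eps^3).
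\end{equation}
By the Gauss equation and \eqref{scal},
$$|A|^2+\mathrm{Ric}(\nu,\nu)=-\tfrac12R_\gamma+\eps^2\big(\tfrac12|\mathring A_1|^2+nH_2+\tfrac\beta2x^{2n}\big)+O(\eps^3).$$
At first order these equations give
\begin{equation}\label{first}
\Delta\varphi_1=-x^n\mathsf T(\nu,\nu)=\tfrac12\big(\operatorname{div}\operatorname{div}\gamma_1-\Delta\tr\gamma_1\big).
\end{equation}
Now multiply \eqref{jac} by $\varphi^{-1}d\mu_\gamma$ and integrate the coefficient of $\eps^2$. Divergence terms integrate to zero, and $z\cdot\nabla H_2$ integrates to $-m\int H_2\,dz$. Since $3n-m=2n+1$, formula \eqref{Gam} becomes
$$(2n+1)\Gamma=-\int|\nabla\varphi_1|^2dz-\frac12\int|\mathring A_1|^2dz+\frac12\mathcal S.$$
Here $\mathcal S$ is the integral of the $\eps^2$ coefficient of $R_\gamma d\mu_\gamma$. By the second variation formula for total scalar curvature at a flat metric,
$$\mathcal S=\int\Big(-\tfrac14|\nabla\gamma_1|^2+\tfrac12|\operatorname{div}\gamma_1|^2-\tfrac12\langle\operatorname{div}\gamma_1,\nabla\tr\gamma_1\rangle+\tfrac14|\nabla\tr\gamma_1|^2\Big)dz.$$
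Take Fourier transforms, and let $\gamma^\perp(\zeta)$ be the restriction of $\hat\gamma_1(\zeta)$ to $\zeta^\perp$. Then \eqref{first} says that $\hat\varphi_1=-\frac12\tr\gamma^\perp$, and so
$$\mathcal S=\frac14\int|\zeta|^2\big(|\tr\gamma^\perp|^2-|\gamma^\perp|^2\big)d\zeta\leq\int|\nabla\varphi_1|^2dz.$$
Therefore $(2n+1)\Gamma\leq-\frac12\int|\nabla\varphi_1|^2dz$. The Euclidean normal of $\partial B$ takes all directions but one. So \eqref{ric} and \eqref{first} show that $\varphi_1$ is not constant.
\end{proof}

\section{Exclusion of bubbles}\label{sbub}

\begin{thm}\label{nobubble}
If (E) holds, then every divergent sequence has $r_*=0$ for large $j$.
\end{thm}

\begin{proof}
Suppose not. We use the bubble $B$, the coordinates, and the notation of Lemma \ref{cap}. Put $\eta=e^{-r_*}$ and $\eps=\eta^n$.

Up to a fixed similarity, our coordinates come from dilating by $1/\eta$ a half-space chart in which the origin is $(0,1)$ and $p_j=(0,\eta)$. In that chart the term $h/(n\sinh^{n-2}r)$ is $x^{n-2}$ times a tensor that is smooth up to $x=0$, and this tensor has no $dx$ components at $(0,0)$. We may assume that the directions $\theta(p_j)$ converge. By (E1) there is then a matrix $\mathsf h\neq0$ such that, uniformly on Euclidean bounded sets,
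\begin{equation}\label{conv}
x^{-n}\big|D^k(\eps^{-1}e-e_1)\big|\to0,\qquad x^{-n}\big|D^k(\eps^{-1}\Lie_{X_j}e-ne_1)\big|\to0\qquad(k\leq2).
\end{equation}
Here $X_j$ is the dilation field centered at any boundary point $(y_j,0)$ with $y_j\to0$. For the contribution of $Q$ we have used that $Q=O(\eta\eps x^{n+1})$ and $X_j=O(1/x)$, together with three derivatives.

\medskip
\emph{Step 1: removing the necks.}
By the implicit function theorem at the horospheres $\{\sigma=-t\}$, there is a continuous family of functions $\bar u_{j,t}$ on $\{|z|\leq4T\}$, $0\leq t\leq1$, with the following properties. Their graphs have $H_g=m\lambda$, their boundary values are $u_j-t$, and $\bar u_{j,t}+t\to0$ in $C^{2,\alpha}$ uniformly in $t$.

The graph with $t=1$ lies in $\Omega_j$, and so does the boundary of each graph with $t>0$. By the strong maximum principle there is no first contact with $\Sigma_j$ at any $t>0$. Hence $\bar u_j=\bar u_{j,0}$ satisfies
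$$w_j=u_j-\bar u_j\geq0\quad\text{on }\{T\leq|z|\leq4T\},\qquad w_j=0\quad\text{on }\{|z|=4T\}.$$
The function $w_j$ solves a linear elliptic equation whose coefficients converge in $C^\alpha$ to those of the Laplace equation. Let $\tau=\max_{|z|=2T}w_j$. The Harnack inequality, the maximum principle and Schauder estimates \cite{GT} give $\|w_j\|_{C^{2,\alpha}}\leq C\tau$ on $\{2T\leq|z|\leq4T\}$.

Fix a cutoff function $\chi$ that is $0$ for $|z|\leq2T$ and $1$ for $|z|\geq3T$. Let $\hat\Sigma_j$ be the closed hypersurface formed by the graph of $\bar u_j+\chi w_j$ and the part of $\mathcal D_j$ beyond $|z|=4T$. Its mean curvature is $H_g=m\lambda+\omega$, where $\omega$ is supported in $\{2T\leq|z|\leq3T\}$ and $|\omega|\leq C\tau$. We claim that
\begin{equation}\label{neck}
\int_{\hat\Sigma_j}\omega\,g(X_j,\nu_g)\,d\mu_g\geq C^{-1}\tau.
\end{equation}
This is trivial if $\tau=0$. Otherwise $w_j/\tau$ subconverges in $C^2$ to a nonzero harmonic function $w\geq0$ that vanishes on $|z|=4T$. The integral divided by $\tau$ then tends to
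$$-\int\Delta(\chi w)\,dz=-\int_{|z|=4T}\partial_{|z|}w,$$
which is positive by Hopf's lemma.

\medskip
\emph{Step 2: comparison with a sphere.}
Let $o'$ be the point with $z=0$ and $\sigma=-2$. In the rest of the proof $V$, $c$, $\theta$ and $\xi$ refer to the origin $o'$. Then $V$ is comparable to $1/x$ on Euclidean bounded sets.

On $\partial B$ we have $V\geq3$ and $c\geq1/2$. Near the base point, the radial directions from the old origin and from $o'$ are both nearly vertical. The normal of $\mathcal D_j$ makes an angle less than $\pi/3$ with the first of them. Hence $c\geq1/4$ on all of $\hat\Sigma_j$, and $2\leq L\leq4$.

By Corollary \ref{outer} and interior estimates for $\bar u_j$, the quantity $|A|+|\nabla A|$ is bounded on $\hat\Sigma_j$. By \eqref{struct} and \eqref{conv}, Proposition \ref{round} applies with a fixed $\Lambda$ and $\delta=C(\eps+\tau)$. It gives vectors $\xi_j$ such that
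\begin{equation}\label{est}
\int_{\hat\Sigma_j}|A-\lambda I|^2d\mu\leq C\delta^2,\qquad\|\xi-\xi_j\|_{L^{m^*}(S^m)}\leq C\delta.
\end{equation}
Since $\delta\to0$, the $\xi_j$ converge to the vector $\xi_\infty$ with $B=B_{\xi_\infty}$. So $B_j=B_{\xi_j}$ is a Euclidean ball of radius $a_j\to1/2$ and center $(y_j,\lambda a_j)$, where $y_j\to0$. We take $X_j$ centered at $(y_j,0)$ and put $\dot e=\Lie_{X_j}e$.

Describe $\hat\Sigma_j$ and $\partial B_j$ as radial graphs by the functions $v_j(\theta)$ and $v_j^0(\theta)$ that give the values of $1/V$ on them. Both are bounded in $C^1$. For $\xi=(\xi^0,\vec\xi\,)$, the sphere $\partial B_\xi$ is given by
$$\lambda v=\xi^0-\sqrt{1-v^2}\;\vec\xi\cdot\theta.$$
This determines $v$ smoothly for $(\lambda,\xi)$ near $(1,\xi_\infty)$. At each point, $\hat\Sigma_j$ is tangent to $\partial B_{\xi(\theta)}$. Hence $|v_j-v_j^0|+|\nabla(v_j-v_j^0)|\leq C|\xi-\xi_j|$. Where $\xi$ is not near $\xi_\infty$ this follows from the $C^1$ bounds. By \eqref{est},
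\begin{equation}\label{w1}
\|v_j-v_j^0\|_{W^{1,m^*}(S^m)}\leq C\delta.
\end{equation}

On such graphs, $\F_b(\dot e;\cdot)$ has the form $\int_{S^m}\Phi_j(\theta,v,\nabla v)\,d\theta$. The area element is $v^{-m}$ times a smooth function of $(v,\nabla v)$, and the radial volume element is $O(v^{-n})\,dv\,d\theta$. Also $|\dot e|+|D\dot e|\leq C\eps v^n$, and $\partial_v$ has length $O(1/v)$. It follows that the derivatives of $\Phi_j$ in $v$ and $\nabla v$ are bounded by $C\eps$. Therefore
\begin{equation}\label{lip}
|\F_b(\dot e;\hat\Sigma_j)-\F_b(\dot e;\partial B_j)|\leq C\eps\delta.
\end{equation}
Moreover, by \eqref{conv} and dominated convergence,
\begin{equation}\label{quad}
\F_g(\dot e;\hat\Sigma_j)=\F_b(\dot e;\hat\Sigma_j)+(\Gamma_0+o(1))\eps^2.
\end{equation}

\medskip
\emph{Step 3: the scalar curvature.}
The operator $R'$ commutes with $\Lie_{X_j}$, and $X_j$ is divergence free. So Lemma \ref{ball} gives
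$$\F_b(\dot e;\partial B_j)=\frac12\int_{B_j}(X_j\phi_j)\,R'(e)\dv,\qquad\phi_j=\phi_{\xi_j}.$$
With $s^2=|y-y_j|^2+x^2$ we have
$$\phi_j=\lambda-\frac{s^2+(\lambda^2-1)a_j^2}{2a_jx},\qquad X_j\phi_j=\frac{(\lambda^2-1)a_j^2-s^2}{2a_jx}.$$
Thus $|X_j\phi_j|\leq\lambda$ on $B_j$, and $X_j\phi_j\to-e^\sigma$. The function $X_j\phi_j$ is positive only on a set whose Euclidean volume tends to zero. By \eqref{scal} and \eqref{conv},
$$R'(e)=E-(\beta+o(1))\eps^2x^{2n}.$$

By (E2), $E\dv=\eps\,\psi_j\,dy\,dx$, where $\psi_j\geq0$ is a $C^n$ function rescaled by $\eta$. By Taylor's theorem, on bounded sets $\psi_j$ differs from a polynomial of degree at most $n$ by $o(\eta^n)=o(\eps)$. Fix a closed ball $K\subset B$. All norms on these polynomials are equivalent, so
$$\sup_{B_j}\psi_j\leq C\int_K\psi_j\,dy\,dx+o(\eps).$$
It follows that
$$\int_{B_j}(X_j\phi_j)\,\psi_j\,dy\,dx\leq-C^{-1}\int_K\psi_j\,dy\,dx+o(1)\sup_{B_j}\psi_j\leq o(\eps).$$
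We conclude that
\begin{equation}\label{matter}
\F_b(\dot e;\partial B_j)\leq\Big(\frac\beta2\int_Be^\sigma x^{2n}\dv+o(1)\Big)\eps^2.
\end{equation}

\medskip
\emph{Step 4: the balance of forces.}
Apply \eqref{flux} to $\hat\Sigma_j$ and $X_j$. By \eqref{neck}, \eqref{lip}, \eqref{quad} and \eqref{matter},
$$\tau\leq C\eps^2+C\eps(\eps+\tau).$$
Hence $\tau\leq C\eps^2$ and $\delta\leq C\eps$.

By \eqref{w1}, $(v_j-v_j^0)/\eps$ subconverges weakly in $W^{1,m^*}$ to a function $v_1$. The derivatives of $\eps^{-1}\Phi_j$, evaluated between $v_j^0$ and $v_j$, are bounded and converge away from the direction of the base point. So
$$\eps^{-2}\big(\F_b(\dot e;\hat\Sigma_j)-\F_b(\dot e;\partial B_j)\big)$$
converges to $n$ times the first variation of $\F_b(e_1;\cdot)$ at $\partial B$ in the direction $v_1$. This first variation is a continuous functional on $W^{1,m^*}$.

To identify it, write $\hat\Sigma_j$ and $\partial B_j$ as $\sigma$-graphs over compact sets, and divide the difference of the graph functions by $\eps$. The quotient is bounded in $L^1_{\mathrm{loc}}$. It solves a linear elliptic equation with right side $f/\eps$, where $f=\omega-(H_g-H)$, and $f/\eps\to-H_1$ locally uniformly. So the quotient subconverges weakly in $W^{2,2}_{\mathrm{loc}}$ to a solution of $\Delta u=H_1$, and $(A-\lambda I)/\eps$ converges weakly to $-\nabla^2u$. By \eqref{est}, $\nabla^2u\in L^2(\R^m)$. Hence $u-u_1$ is affine.

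In particular $|v_1|\leq C|z|^{-2}|u|$ tends to zero at the direction of the base point. Since $m^*\leq m$, cutting off near that direction approximates $v_1$ in $W^{1,m^*}$. By \eqref{mixed}, the first variation equals $\int H_1u\,dz$. This is $\int H_1u_1\,dz$, because $H_1$ is orthogonal to affine functions.

Combining this with \eqref{flux}, \eqref{neck}, \eqref{quad} and \eqref{matter} gives
$$0\leq\limsup_j\,\eps^{-2}\F_g(\dot e;\hat\Sigma_j)\leq\Gamma,$$
which contradicts Proposition \ref{force}.
\end{proof}

\section{Existence and uniqueness of the foliation}\label{sfol}

For the radial graph $r=\ell+u(\theta)$ we have, with derivatives taken in $g_0$,
$$H=mc\coth r-\frac1{\sinh r}\operatorname{div}\frac{c\nabla u}{\sinh r},\qquad c=\Big(1+\frac{|\nabla u|^2}{\sinh^2r}\Big)^{-1/2}.$$
Define
$$\mathcal N_\ell(u)=\sinh^2\ell\,(H-m\coth\ell),\qquad\mathcal P_\ell(u)=\sinh^n\ell\,(H_g-H).$$
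The equation $H_g=m\coth\ell$ becomes
\begin{equation}\label{cmc}
\mathcal N_\ell(u)+\sinh^{2-n}\ell\;\mathcal P_\ell(u)=0.
\end{equation}
Both operators are affine in $\nabla^2u$. If $Q=0$, their coefficients are smooth functions of $(e^{-\ell},\theta,u,\nabla u)$ up to $e^{-\ell}=0$, where
$$\mathcal N_\infty(u)=e^{-2u}\Big(-\Delta u+\big(1-\tfrac m2\big)|\nabla u|^2+\tfrac m2\Big)-\tfrac m2,\qquad\mathcal P_\infty(u)=-\tfrac12e^{-nu}\tr_{g_0}h.$$
The tensor $Q$ changes the coefficients of $\mathcal P_\ell$, and their first derivatives in $(\ell,u,\nabla u)$, by $O(e^{-\ell})$. So on bounded sets the two operators converge in $C^1$ as maps from $W^{2,n}(S^m)$ to $L^n(S^m)$, and their $\ell$-derivatives tend to zero.

\begin{prop}\label{center}
Let $\Sigma_j$ be a divergent sequence with $r_*=0$. Then $\mathbf p$ is not spacelike. If $\mathbf p$ is timelike and the coordinates are balanced, then $\Sigma_j=\{r=\ell_j+u_j\}$, where $\coth\ell_j=\lambda_j$ and $u_j\to0$ in $W^{2,n}$.
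\end{prop}

\begin{proof}
By Corollary \ref{outer} and Lemma \ref{mean}, Proposition \ref{round} applies with fixed $\Lambda$ and $\delta$. Moreover $V^nf\to\frac12\tr_{g_0}h$ and $V^{-m}d\mu\to d\theta$ uniformly. Since $L\to\infty$, the maps $L\xi$ subconverge in $L^1(S^m)$ to a constant vector $\xi_\infty$, which is not spacelike.

By Proposition \ref{round}(i), the functions $v=L/V$ are uniformly Lipschitz on $S^m$. They satisfy $\lambda v=-\langle Z/V,L\xi\rangle$. Hence $v\to-\langle(1,\theta),\xi_\infty\rangle$ uniformly. As $\max v=1$, we have $\xi_\infty\neq0$.

Since $Z\wedge\nu=-Z\wedge\xi$, formula \eqref{flux0} gives
$$0=\int_{\Sigma_j}V^nf\;\frac ZV\wedge L\xi\;V^{-m}d\mu\longrightarrow\frac12\,\mathbf p\wedge\xi_\infty.$$
So $\mathbf p$ is a multiple of $\xi_\infty$, which proves the first assertion.

In the balanced case we get $\xi_\infty=(1,0)$. Then $v\to1$, and $L^2/\sinh^2\ell=-\langle L\xi,L\xi\rangle\to1$. Thus $u_j\to0$ uniformly and $|\nabla u_j|\leq C$. In \eqref{cmc} the leading coefficients converge uniformly to those of the Laplacian, and the other terms are bounded. The Calder\'on--Zygmund estimate \cite{GT} bounds $u_j$ in $W^{2,n}$, so $u_j\to0$ in $C^1$. The lower order terms then tend to zero, and the same estimate gives convergence in $W^{2,n}$.
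\end{proof}

\begin{prop}\label{exist}
Suppose that $\mathbf p=(p_0,0)$ with $p_0\neq0$. There is a neighborhood of $0$ in $W^{2,n}$ in which \eqref{cmc} has exactly one solution $u_\ell$ for each large $\ell$. Both $u_\ell$ and $\partial_\ell u_\ell$ tend to zero in $W^{2,n}$.
\end{prop}

\begin{proof}
The spatial part of $\sinh^{-m}\ell\,(V\nu-WZ)\,d\mu$ is $J_\ell(u)\,d\theta$, where
$$J_\ell(u)=\Big(\frac{\sinh r}{\sinh\ell}\Big)^m(\theta-\coth r\,\nabla u)\longrightarrow e^{mu}(\theta-\nabla u).$$
By \eqref{flux0}, $\int\mathcal N_\ell(u)J_\ell(u)\,d\theta=0$ for all $u$. Let $\Pi$ be the projection that removes the first spherical harmonics, and set
$$\Psi_\ell(u)=\Big(\Pi\big(\mathcal N_\ell(u)+\sinh^{2-n}\ell\;\mathcal P_\ell(u)\big),\ \int\mathcal P_\ell(u)J_\ell(u)\,d\theta\Big).$$
Solutions of \eqref{cmc} are zeros of $\Psi_\ell$. Conversely, at a zero of $\Psi_\ell$ the left side of \eqref{cmc} is a first harmonic $a\cdot\theta$ with $\int(a\cdot\theta)J_\ell(u)\,d\theta=0$. For small $u$ this forces $a=0$.

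The maps $\Psi_\ell$ converge in $C^1$ to
$$\Psi_\infty(u)=\Big(\Pi\,\mathcal N_\infty(u),\ -\frac12\int e^{-u}(\theta-\nabla u)\tr_{g_0}h\,d\theta\Big),$$
and $\partial_\ell\Psi_\ell\to0$. We have $\Psi_\infty(0)=0$ because the coordinates are balanced. The derivative of the first component at $0$ is $-\Delta-m$. It is onto the range of $\Pi$, and its kernel consists of the functions $a\cdot\theta$. The derivative of the second component sends $a\cdot\theta$ to $\frac12p_0a$. So $d\Psi_\infty(0)$ is invertible, and the implicit function theorem applies uniformly for large $\ell$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{spacelike}]
Let $\mathbf p$ be timelike. By Proposition \ref{exist} and elliptic regularity, the graphs $\Sigma^\ell$ form a smooth family. Since $\partial_\ell(\ell+u_\ell)\to1$ uniformly, they foliate a neighborhood of infinity.

If (i) or (ii) failed for every $r_0$, Lemma \ref{mean}(ii) would give a divergent sequence of hypersurfaces, none of which is a leaf. By Theorem \ref{nobubble} in case (i), or Proposition \ref{easy} in case (ii), we have $r_*=0$ for large $j$. Propositions \ref{center} and \ref{exist} then show that $\Sigma_j=\Sigma^{\ell_j}$, a contradiction.

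Now consider any CMC foliation, given by a function $F$. For large $t$ the set $\{F\geq t\}$ is a product over $\{F=t\}$, so the leaves are connected and enclosing. By Lemma \ref{mean}(ii), their $g$-unit normal field has positive divergence. The divergence theorem shows that they are outer-minimizing. So (iii) follows from (ii).

If $\mathbf p$ is spacelike, the same arguments produce a divergent sequence with $r_*=0$, which contradicts Proposition \ref{center}.
\end{proof}

We finish by showing that hypothesis (E) cannot be omitted from Theorem \ref{main}(i).

\begin{exam}\label{example}
Take $Q=0$ and $h=\psi g_0$, where $\psi\geq0$ is a nonzero smooth function of $|\theta_n|$ that vanishes near the poles. The mass vector is timelike and the coordinates are balanced. By uniqueness, $\Sigma^\ell$ is rotationally symmetric. The metric is hyperbolic on a cone around the axis, so near a pole $\Sigma^\ell$ is part of a geodesic sphere of radius $\ell$. For large $\ell$, the sphere $S$ of radius $\ell$ that is externally tangent at this pole lies inside the cone.

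The embedded Delaunay hypersurfaces of $\H^n$ with mean curvature $m\coth\ell$ converge, as their necks shrink, to a chain of tangent spheres \cite{Hsiang}. The convergence is smooth away from the tangency points. Join $\Sigma^\ell$ to $S$ by such a neck, interpolating on a fixed annulus in each sheet. We obtain an embedded sphere on which $H_g-m\coth\ell$ is supported in the two annuli, and tends to zero in $C^\infty$ with the neck size.

Remove this error by a conformal factor that differs from $1$ only near the annuli, equals $1$ on the sphere, and has the required normal derivative there. Do this for a rapidly increasing sequence of values of $\ell$, with necks so small that the total change of metric decays faster than any exponential, together with all its derivatives. The new metric is smoothly conformally compact and has the same tensor $h$. It contains enclosing CMC spheres, arbitrarily far out, that are not leaves.
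\end{exam}

\end{document}
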